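\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Endpoint estimates for convex domains]{Endpoint local smoothing and a characterization of quasiradial multipliers for convex domains in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B15}

\begin{abstract}
Let $\rho$ be the Minkowski functional of an arbitrary bounded convex domain in $\R^2$. We prove the local smoothing estimate for $e^{it\rho(D)}$ on $L^q$, $q>4$, with no $\epsilon$-loss and with no assumption on the smoothness or curvature of the boundary. It follows that for $1<p<4/3$ every radial $L^p$ multiplier $m(|\cdot|)$ gives an $L^p$ multiplier $m\circ\rho$. The converse holds exactly when the domain has positive affine perimeter, and in that case these multipliers are characterized by the $L^p$ norms of their localized kernels.
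\end{abstract}
\maketitle

\section{Introduction}

Most theorems about the space $M^p$ of Fourier multipliers of $L^p$ give conditions that are sufficient but not necessary. Radial multipliers in high dimensions are a remarkable exception. Fix $\phi\in C_c^\infty((1/2,2))$ with $\sum_k\phi(2^{-k}s)=1$ for $s>0$. Heo, Nazarov and Seeger proved the following.

\begin{customthm}{A}[\cite{hns}]
If $d\ge4$ and $1<p<\frac{2(d-1)}{d+1}$, then
\[
\|m(|\cdot|)\|_{M^p(\R^d)}\approx\sup_{s>0}\big\|\mathcal F^{-1}[\phi(|\cdot|)m(s|\cdot|)]\big\|_p .
\]
\end{customthm}

The radial multiplier conjecture asks for the same equivalence when $d\ge2$ and $1<p<\frac{2d}{d+1}$. In that range it holds for multipliers acting on radial functions \cite{gs}. Cladek \cite{cl3} made progress in dimensions three and four, and Kim \cite{kim} extended Theorem A to smooth distance functions with curved level sets. In the plane, the theorem of Carbery, Gasper and Trebels \cite{cgt} has the sharp Sobolev index, and the local smoothing theorem of Guth, Wang and Zhang \cite{gwz} gives the conjecture up to an $\epsilon$ of smoothness.

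In this paper we replace the disc by a general convex domain. Let $\Omega\subset\R^2$ be open and convex, with
\begin{equation}\label{M}
\{|\xi|<1\}\subset\Omega\subset\{|\xi|<2^M\},
\end{equation}
and let $\rho(\xi)=\inf\{s>0:\xi/s\in\Omega\}$. Seeger and Ziesler \cite{sz} studied the Bochner-Riesz multipliers $(1-\rho)_+^\lambda$. Cladek \cite{cl1} proved the $L^4$ estimate for the associated square function, also for nonisotropic dilations, and so extended \cite{cgt} to the \emph{quasiradial} multipliers $m\circ\rho$. For $1<p<4/3$ she showed in \cite{cl2} that $m\circ\rho\in M^p$ for every $\Omega$ if $(1+|t|)^{1/2+\epsilon}\mathcal F[\phi\, m(s\cdot)](t)$ is bounded in $L^{p/(2-p)}$ uniformly in $s$. Both \cite{sz} and \cite{cl2} have better exponents for domains that are flatter than the disc.

The endpoint results above depend on the decay of the Fourier transform of surface measure. A convex curve need have no such decay, and its curvature may be an arbitrary measure. Our main result is that the endpoint estimate holds nonetheless.

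\subsection*{Notation}
The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $M$, on Lebesgue exponents and on fixed cutoff functions, but not otherwise on $\Omega$. We write $U(t)=e^{it\rho(D)}$, and $Uf(z)=U(t_z)f(x_z)$ for $z=(x_z,t_z)\in\R^2\times\R$. The spectrum of a function is the support of its Fourier transform. For a function $m$ on $\R$ put
\[
\|m\|_{B_p}=\Big(\int|\widehat m(t)|^p(1+|t|)^{1-p/2}\,dt\Big)^{1/p}.
\]

\begin{theorem}\label{main}
Let $4<q<\infty$ and $\chi\in C_c^\infty(\R^2\setminus\{0\})$. For every convex $\Omega$ satisfying \eqref{M},
\[
\int_\R\|U(t)\chi(D)f\|_q^q\,(1+|t|)^{1-q/2}\,dt\lesssim\|f\|_q^q .
\]
\end{theorem}

After rescaling, this gives $\|Uf\|_{L^q(\R^2\times[0,1])}\lesssim R^{1/2-2/q}\|f\|_q$ for $f$ of frequency $R\ge1$, which is local smoothing with the critical number of derivatives. Recall that the \emph{affine perimeter} of $\Omega$ is positive if and only if the curvature of $\partial\Omega$, which exists almost everywhere, is nonzero on a set of positive length.

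\begin{theorem}\label{mult}
Let $1<p<4/3$ and let $m$ be bounded and measurable.
\begin{enumerate}[(i)]
\item For every $\Omega$ we have $\|m\circ\rho\|_{M^p}\lesssim\sup_{s>0}\|\phi\, m(s\cdot)\|_{B_p}$.
\item If $\Omega$ has positive affine perimeter, then, with constants depending on $\Omega$,
\[
\|m\circ\rho\|_{M^p}\approx\sup_{s>0}\big\|\mathcal F^{-1}[\phi(\rho)m(s\rho)]\big\|_p\approx\sup_{s>0}\|\phi\, m(s\cdot)\|_{B_p}.
\]
\item If $\Omega$ has zero affine perimeter, then the condition in (i) is not necessary.
\end{enumerate}
\end{theorem}

For the disc, (ii) is the planar case of the radial multiplier conjecture. Comparing it with (i) shows that no convex domain has fewer multipliers than the disc.

\begin{corollary}\label{cor}
For $1<p<4/3$ and every $\Omega$,
\[
\|m\circ\rho\|_{M^p}\lesssim\|m(|\cdot|)\|_{M^p}\lesssim\sup_{s>0}\|\phi\, m(s\cdot)\|_{B^{2/p-1}_{2,p}},
\]
where the last norm is the Besov norm. Moreover, $(1-\rho)_+^{2/p-3/2}$ is a multiplier of weak type $(p,p)$.
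\end{corollary}

For the disc the weak type bound is due to Seeger \cite{see}. We do not treat the nonisotropic dilations of \cite{cl1}. Theorem \ref{main} will be deduced from the following level set estimate, in which $\Sigma=\{\xi:1/2<\xi_2<2,\ |\xi_1|<\xi_2\}$.

\begin{proposition}\label{mainprop}
Let $f\in L^2$ have spectrum in a fixed compact subset of $\Sigma$, and suppose $|f|\le1$. Then for $0<\mu\le1/2$,
\[
\iint_{\{t\ge1,\ |U(t)f(x)|>\mu t^{1/2}\}}t\,dx\,dt\lesssim\mu^{-4}\log^C(1/\mu)\,\|f\|_2^2 .
\]
\end{proposition}

For $t\approx R$, square function methods give this bound with $\log R$ in place of $\log(1/\mu)$. Our task is therefore to localize to cubes of side $\mu^{-C}$ without losing even a constant at each scale. As in Wolff's induction on scales \cite{wolff}, we assign each wave packet to a single smaller cube. We do this by positive operators whose sum is at most the identity, so that no energy is counted twice. An incidence estimate with a power gain shows that few packets are claimed by two cubes, and it also separates different ranges of $t$. We use two recent results, due to Cushman, Demeter and Wu \cite{cdw} and to Roy \cite{roy}, which are stated below as Theorems B and C.

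\section{Preliminaries on convex domains in $\R^2$}

Let $\gamma(\eta)=\rho(\eta,1)$. This function is convex and Lipschitz. Write $\gamma'$ for its right derivative and $\kappa$ for the measure $\gamma''$, which has mass $O(1)$. The gradient of $\rho$ at $(\eta,1)$ is $v(\eta)=(\gamma',\gamma-\eta\gamma')$, and $dv=(1,-\eta)\,d\kappa$. We identify $z=(x,t)$ with the function
\[
z(\eta)=x_1\eta+x_2+t\gamma(\eta).
\]
If $y=x+tv(\eta)$, then $y_1=z'(\eta)$ and $y_2+\eta y_1=z(\eta)$.

\subsection*{Decomposition of $\partial\Omega$}
We use a dyadic version of the decompositions in \cite{sz,cl2}. For $r\ge1$ let $\Theta_r$ consist of the maximal dyadic intervals $\theta\subset[-2,2]$ with $|\theta|\le1$ and $|\theta|\kappa(3\theta)\le1/r$. We call them \emph{caps}. By maximality, adjacent caps differ in length by a factor of at most $2$, and
\begin{equation}\label{sat}
\kappa(7\theta)>(2r|\theta|)^{-1}\qquad\text{if }|\theta|<1 .
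\end{equation}
So the number of caps of length $\ell$ is $O(\min(\ell^{-1},r\ell))$, and $\#\Theta_r\lesssim r^{1/2}$. If $R\ge r$, then $\Theta_R$ refines $\Theta_r$.

Put $\theta^*=\frac54\theta$; these intervals intersect only for equal or adjacent caps. Choose real bump functions $\chi_\theta$ adapted to $\theta^*$ such that $\sum\chi_\theta^2\le1$, with equality on $[-1,1]$. Let $P_\theta$ have multiplier $\chi_\theta(\xi_1/\xi_2)\psi(\xi_2)$, where $\psi\in C_c^\infty((1/4,4))$, $0\le\psi\le1$, and $\psi=1$ on $[1/2,2]$. Then $\sum P_\theta^2\le I$, with equality on functions with spectrum in $\Sigma$. Let $\eta_\theta$ be the center of $\theta$, let $v_\theta=v(\eta_\theta)$, and put
\[
|y|_\theta=|\theta||y_1|+|y_2+\eta_\theta y_1|,\qquad\jb y_\theta=1+|y|_\theta,\qquad w_\theta(y)=|\theta|\jb y_\theta^{-5/2}.
\]

\begin{lemma}\label{count}
For an interval $I$ let $N_r(I)$ be the number of $\theta\in\Theta_r$ with $\theta^*\cap I\ne\emptyset$. Then
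\[
N_r(I)\lesssim1+(r|I|\kappa(2I))^{1/2},\qquad N_r(I)\lesssim\log(2r)+(r|I|\kappa(I))^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $I'$ be $2I$ or $I$. By \eqref{sat}, $O(\min(|I'|/\ell,r\ell\kappa(I')))$ caps of length $\ell<1$ satisfy $7\theta\subset I'$. Sum over dyadic $\ell$. If $I'=2I$, the other caps counted have length $1$ or $\gtrsim|I|$, so there are $O(1)$ of them. If $I'=I$, there are $O(1)$ others of each length.
\end{proof}

\subsection*{Kernel estimates}

\begin{lemma}\label{kernel}
Let $\theta\in\Theta_r$. The kernels of $U(t)P_\theta$ and $U(t)P_\theta^2$ have the form $k(y+tv_\theta)$, where $\int|k|^2w_\theta^{-1}\lesssim(1+|t|/r)^3$. In particular
\[
|k*h|^2\lesssim(1+|t|/r)^3\,w_\theta*|h|^2,\qquad\text{and}\qquad\int|k|\jb y_\theta^{1/5}dy\lesssim1\ \text{ if }|t|\lesssim r .
\]
\end{lemma}

\begin{proof}
Put $\xi=(|\theta|\zeta_1+\eta_\theta\zeta_2,\zeta_2)$ and $T=1+|t|/r$. Then $t(\rho(\xi)-v_\theta\cdot\xi)=\zeta_2\Gamma(\zeta_1/\zeta_2)$, where $\Gamma(0)=\Gamma'(0)=0$ and $\Gamma''$ has mass at most $T$ on $[-1,1]$. So $\widehat k$, as a function $a(\zeta)$, has bounded support, its gradient is $O(T)$, and its second derivatives are measures of mass $O(T^2)$. Hence $\|\nabla a(\cdot+h)-\nabla a\|_2^2\lesssim T^3|h|$, and $\|a\|_{H^{5/4}}^2\lesssim T^3$. This is the first claim. The others follow by Cauchy-Schwarz.
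\end{proof}

Call $g\in L^2$ \emph{admissible at scale $R$} if it has spectrum in $\Sigma$ and $\|P_\theta g\|_\infty\lesssim1$ for all $\theta\in\Theta_R$. The function $f$ in Proposition \ref{mainprop} is admissible at every scale.

\begin{lemma}\label{avg}
Let $g$ be admissible at scale $R$, let $|t|\lesssim R$, $r\le R$ and $\tau\in\Theta_r$, and put $F_\tau=P_\tau U(t)g$. Then $|F_\tau|^2\lesssim R/r$. For $j\ge1$, the average of $|F_\tau|^2$ over any translate of $\{|y|_\tau\le j\}$ is $O(R/(rj)+j)$.
\end{lemma}

\begin{proof}
Write $F_\tau=\sum_{\theta\in\Theta_R}P_\tau U(t)P_\theta^2g$. Each term is $O(1)$, and at most $N_R(\tau^*)\lesssim(R/r)^{1/2}$ terms are nonzero. Majorize the average by convolution with a bump whose spectrum lies in $\{|u_1-\eta_\tau u_2|\le|\tau|/j,\ |u_2|\le1/j\}$. If $u=\xi-\xi'$, where $\xi,\xi'$ have slopes $\eta,\eta'\in\tau^*$, then
\[
u_1-\eta_\tau u_2=\xi_2(\eta-\eta')+u_2(\eta'-\eta_\tau).
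\]
So only $|\eta-\eta'|\lesssim|\tau|/j$ contributes. Divide $\tau^*$ into $\lceil j\rceil$ equal intervals $I$. The number of contributing pairs of caps is $\lesssim\sum_IN_R(I)^2\lesssim j+R|\tau|\kappa(3\tau)/j$.
\end{proof}

\subsection*{Regular directions}
By approximation and Fatou's lemma it is enough to prove Proposition \ref{mainprop} for smooth $\partial\Omega$. We assume smoothness until that proof is complete. Say that $\G\subset[-2,2]$ is \emph{$E$-regular at scale $r$} if for $\eta\in\G$ and $|\eta'|\le4$,
\begin{equation}\label{reg}
E^{-1}|\eta-\eta'|-Er^{-1/2}\le|\gamma'(\eta)-\gamma'(\eta')|\le E|\eta-\eta'|+Er^{-1/2}.
\end{equation}

\begin{lemma}\label{good}
Let $2\le E\le r^{1/4}$. After removing $O(E^{-1/2}r^{1/2}\log r)$ caps from $\Theta_r$, the remaining caps, which we call \emph{good}, satisfy $E^{-2}r^{-1/2}\lesssim|\theta|\le Er^{-1/2}$, and their union is $3E^2$-regular at scale $r$.
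\end{lemma}

\begin{proof}
Consider closed intervals $I\subset[-10,10]$ with $|I|\ge Er^{-1/2}$. Let $V_1$ be the union of those with $\kappa(I)>E|I|$, and $V_2$ the union of those with $\kappa(I)<|I|/E$. Passing to subcovers of bounded overlap gives $|V_1|\lesssim1/E$ and $\kappa(V_2)\lesssim1/E$. Each $V_i$ has $O(r^{1/2}/E)$ components. Remove the caps that meet $V_1\cup V_2$. The second bound in Lemma \ref{count} and Cauchy-Schwarz give the stated number of them. On the remaining caps, all difference quotients of $\gamma'$ with step between $Er^{-1/2}$ and $8$ lie in $[1/E,E]$. This gives \eqref{reg} and, with the definition of $\Theta_r$ and \eqref{sat}, the bounds on $|\theta|$.
\end{proof}

\section{$L^4$ estimates}

The following inequality was used in \cite{cdw} to give a new proof of the square function estimate of \cite{gwz}. Its hypothesis can be checked using convexity alone.

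\begin{customthm}{B}[{\cite[Theorem 1.1]{cdw}}]
Let $F_1,\dots,F_N\in L^4$ satisfy $\int F_iF_j\overline{F_kF_l}=\int F_iF_l\overline{F_jF_k}=0$ whenever $i<j<k<l$. Then
\[
\Big\|\sum F_i\Big\|_4\le C(1+\log N)^2\Big\|\Big(\sum|F_i|^2\Big)^{1/2}\Big\|_4 .
\]
\end{customthm}

\begin{proposition}\label{L4}
Let $r\ge2$, let $H(x,t)=\sum_{\tau\in\Theta_r}U(t)P_\tau h_\tau(x)$, and let $Z\subset\R^2\times[-2r,2r]$ be $1$-separated.
\begin{enumerate}[(a)]
\item If $h_\tau=P_\tau f$ and $|f|\le1$, then $\sum_{z\in Z}|H(z)|^4\lesssim r\log^Cr\,\|f\|_2^2$.
\item If $|h_\tau|\le2|P_\tau U(t_0)g|$, where $g$ is admissible at a scale $R\ge r^2$ and $|t_0|\lesssim R$, then $\sum_{z\in Z}|H(z)|^4\lesssim R\log^Cr\sum_\tau\|h_\tau\|_2^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
After splitting $\Theta_r$ into $O(\log r)$ families, we may assume that the caps $\tau_1<\tau_2<\cdots$ have a common length $\ell$ and that their centers $\eta_i$ are $100\ell$-separated. Let $F_i=\varphi(t/r)U(t)P_{\tau_i}h_{\tau_i}$, where $\varphi$ is Schwartz, $\varphi\ge1$ on $[-2,2]$, and $\varphi$ has spectrum in a small interval $[-c_0,c_0]$.

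Given $j<k$, let $L$ be the affine function equal to $\gamma$ at $\eta_j-20\ell$ and at $\eta_k+20\ell$. By \eqref{sat}, $L-\gamma\gtrsim1/r$ on $\tau_j^*\cup\tau_k^*$. By convexity, $\gamma-L\gtrsim1/r$ on $\tau_i^*$ for $i\notin[j,k]$. If $c_0$ is small, the linear functional $\xi_3-\xi_2L(\xi_1/\xi_2)$ is therefore negative on the spectra of $F_j$ and $F_k$, and positive on the spectrum of $F_i$ for $i\notin[j,k]$. So Theorem B applies. Put $g_\tau=w_\tau*|h_\tau|^2$. Since $\sum F_i$ has bounded spectrum, Lemma \ref{kernel} gives
\[
\sum_{z\in Z}|H(z)|^4\lesssim\log^Cr\iint(1+|t|/r)^{-2}\Big|\sum_\tau\widehat{g_\tau}(u)e^{itu\cdot v_\tau}\Big|^2dt\,du .
\]
For $T\ge r$, Plancherel's theorem bounds the integral over $|t|\le T$ of the squared sum by a constant times
\[
T^2\int\Big|\sum_{\tau:\ s<u\cdot v_\tau\le s+1/T}\widehat{g_\tau}(u)\Big|^2ds .
\]
The function $u\cdot v(\eta)$ changes monotonicity at most once. Hence each inner sum splits into $O(\log r)$ sums over dyadic intervals $I$ of indices, and each $I$ occurs for a set of $s$ of measure at most $1/T$. Let $g_I=\sum_{\tau\in I}g_\tau$, and let $\mathcal U_I$ be the set of $u$ such that $|u\cdot(v_\tau-v_{\tau'})|\le1/r$ for all $\tau,\tau'\in I$. We obtain
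\begin{equation}\label{env}
\sum_{z\in Z}|H(z)|^4\lesssim r\log^Cr\sum_I\int_{\mathcal U_I}|\widehat{g_I}|^2 .
\end{equation}

(a) By positivity, $\sum_I\|g_I\|_2^2\lesssim\log r\,\|\sum g_\tau\|_2^2$. The rest is C\'ordoba's argument \cite{cor}. We have $w_\tau\lesssim\sum_\lambda\lambda^{-1/2}w_\tau^\lambda$, where $\lambda\ge1$ is dyadic and $w^\lambda_\tau\ge0$ is an $L^1$-normalized bump adapted to $\{|y|_\tau\le\lambda\}$, with spectrum in the dual box. Replace $w_\tau$ by $w_\tau^\lambda$. Divide frequency space into the ball $\lambda|u|\lesssim\ell$ and $O(\log r)$ shells $\lambda|u|\approx2^{-i}$. On such a shell, group the caps into intervals $J$ of length $2^i\ell$; on the ball take $2^i=1/\ell$. The sums $g_J$ then have boundedly overlapping spectra, so the region contributes $\lesssim\sum_J\|g_J*\Phi_J\|_2^2$. Here $\Phi_J$ is an $L^1$-normalized bump adapted to $\lambda B_J$, where $B_J=\{|y_1|\le1/\ell,\ |y_2+\eta_Jy_1|\le2^i\}$.

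The $\ell^2$-valued multiplier of $(P_\tau)_{\tau\subset J}$ is bounded and is smooth at the scale dual to $B_J$. Therefore $\sum_{\tau\subset J}|P_\tau f|^2$ has average $O(1)$ on every translate of $B_J$, and $\|g_J*\Phi_J\|_\infty\lesssim1$. Since $\sum_J\|g_J\|_1\lesssim\|f\|_2^2$, (a) follows.

(b) Relabel $I$ as $\{\tau_1,\dots,\tau_N\}$. For $\tau=\tau_i$ put $j=\min(i,N+1-i)$. If $u\in\mathcal U_I$, the sequence $u\cdot v_{\tau_k}$ has total variation $O(1/r)$. Also
\[
u\cdot(v_{\tau_{k+2}}-v_{\tau_k})=\kappa([\eta_k,\eta_{k+2}])\,(u_1-s_ku_2)
\]
for some $s_k\in[\eta_k,\eta_{k+2}]$. So \eqref{sat} gives $\sum_k|u_1-s_ku_2|\lesssim\ell$. On one side of $\eta_\tau$ we have $|u_1-su_2|\ge|u_1-\eta_\tau u_2|$. For $j\ge10$ it follows that $|u_1-\eta_\tau u_2|\lesssim\ell/j$, and the spacing of the $s_k$ gives $|u_2|\lesssim1/j$.

Thus on $\mathcal U_I$ we may replace $g_\tau$ by $g_\tau*\Phi_\tau$, where $\Phi_\tau$ is an $L^1$-normalized bump adapted to $\{|y|_\tau\le j\}$. For $j<10$ we leave $g_\tau$ unchanged. By Lemma \ref{avg} and $N\lesssim r^{1/2}$, the sum of the new functions is bounded by
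\[
C\sum_{j\le N}\Big(\frac R{rj}+j\Big)\lesssim\frac Rr\log r .
\]
Its $L^1$ norm is $\lesssim\sum_{\tau\in I}\|h_\tau\|_2^2$. Insert these bounds in \eqref{env}.
\end{proof}

We deduce that the points where $Uf$ is nearly as large as possible form an essentially one-dimensional set.

\begin{lemma}\label{KT}
Let $f$ and $\mu$ be as in Proposition \ref{mainprop}, and let $2\le\lambda\le R$. Let $Z$ be a $1$-separated subset of a ball of radius $\lambda$, on which $R\le t_z\le2R$ and $|Uf(z)|\ge\mu R^{1/2}$. Then $\#Z\lesssim\mu^{-24}\lambda\log^C\lambda$.
\end{lemma}

\begin{proof}
Let $(x_0,t_0)$ be the center of the ball, and let $\lambda'=C'\mu^{-10}\lambda$ with $C'$ large. Since $|y|_\theta\gtrsim|\theta||y|$, the kernels in Lemma \ref{kernel} satisfy, for $r\le\lambda^2$ and $|t|\lesssim r$,
\begin{equation}\label{tail}
\sum_{\theta\in\Theta_r}\int_{|y|\ge\lambda'}|k|\lesssim\sum_\ell\min(\ell^{-1},r\ell)(\ell\lambda')^{-1/5}\lesssim C'^{-1/5}\mu^2r^{1/2}.
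\end{equation}
Suppose $\lambda\ge R^{1/2}$. Let $V$ be the $2\lambda'$-neighborhood of the curve $x_0+t_0v(\eta)$, $|\eta|\le2$. Then $|V|\lesssim\mu^{-20}R\lambda$. Take $r=R$ and $h_\tau=P_\tau(f\one_V)$. By \eqref{tail}, $|H|\ge\mu R^{1/2}/2$ on $Z$, and Proposition \ref{L4}(a) gives the claim.

Suppose $\lambda\le R^{1/2}$. Take $r=\lambda$, $V=B(x_0,2\lambda')$ and $h_\tau=\one_VP_\tau U(t_0)f$, and measure time from $t_0$. By \eqref{tail} and Lemma \ref{avg}, again $|H|\ge\mu R^{1/2}/2$ on $Z$. Lemma \ref{avg} with $j=1+|\tau|\lambda$ gives $\sum\|h_\tau\|_2^2\lesssim|V|(R/\lambda)\log\lambda$. Now apply Proposition \ref{L4}(b).
\end{proof}

\section{An incidence estimate}

In this section $\epsilon>0$ is a small absolute constant, $\delta_0>0$ is small in terms of $\epsilon$, and $r$ is large. Let $K\approx r^\epsilon$ be a power of $2$, let $E=r^{\delta_0}$, and let $\G$ be $E$-regular at scale $r$. We write $A\lessapprox B$ if $A\le E^{C_\epsilon}B$. In $K^C$ the exponent does not depend on $\epsilon$.

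\subsection*{A consequence of decoupling}
The following is the main theorem of \cite{roy}, combined with the bound $O(R^{1/2})$ for covering numbers from \cite{sz}.

\begin{customthm}{C}[\cite{roy}]
Let $\Gamma$ be smooth and convex on $[0,1]$ with $0\le\Gamma'\le1$, and let $R\ge1$, $\epsilon>0$. There is a partition of $[0,1]$ into at most $C_\epsilon R^{1/2+\epsilon}$ intervals $I=[a,b]$, each with $(b-a)(\Gamma'(b)-\Gamma'(a))\le2/R$, such that
\[
\|F\|_6\le C_\epsilon R^\epsilon\Big(\sum_I\|F_I\|_6^2\Big)^{1/2}
\]
whenever $F$ has spectrum in $\{0\le\xi_1\le1,\ |\xi_2-\Gamma(\xi_1)|\le1/R\}$. Here $\widehat{F_I}=\one_I(\xi_1)\widehat F$, and $C_\epsilon$ does not depend on $\Gamma$.
\end{customthm}

\begin{lemma}\label{LV}
Let $r^{-1/2}\lesssim\sigma/\omega\le1/100$. For $\eta\in\G$ let $u_\eta=O(1)$ be a function on $\R^2$ with spectrum in $\{(\alpha,\beta):1/2\le\sigma|\alpha|\le2,\ \omega|\beta|\le1\}$, and put
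\begin{equation}\label{h}
h(z)=\int_\G u_\eta(z(\eta),z'(\eta))\,d\eta .
\end{equation}
In any time interval of length $\omega^2/\sigma$, the set $\{|h|\ge1/K\}$ can be covered by $\lessapprox K^C(\sigma\omega)^{-1}\int_\G\|u_\eta\|_1\,d\eta$ balls of radius $\sigma$.
\end{lemma}

\begin{proof}
We lift Theorem C to the cone by the iteration of Pramanik and Seeger \cite{ps}; see also \cite{bd}. Rescale so that $\sigma=1$, and let $b=1/\omega$. At a cost of $K^C$ we may assume that $|\alpha-\alpha_0|\le K^{-2}$ on the spectra, where $\alpha_0>0$. For a dyadic interval $J$, let $h^J$ be the integral over $J\cap\G$, multiplied by a cutoff for the time interval with spectrum in $[-b^2,b^2]$. By \eqref{reg}, on the spectrum of $h^J$ we have $\xi_2=\alpha$, the slope $\xi_1/\xi_2$ is within $2b$ of $J\cap\G$, and $|\xi_3-\rho(\xi_1,\xi_2)|\lesssim Eb^2$.

Let $Kb\le|J|=\Delta\le1/K$, fix $\eta_0\in J\cap\G$, and put $\tilde\gamma(s)=\gamma(\eta_0+s)-\gamma(\eta_0)-s\gamma'(\eta_0)$. On the spectrum of $h^J$, with $s=\xi_1/\xi_2-\eta_0$,
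\[
\big(\xi_1-\eta_0\xi_2,\ \xi_3-v(\eta_0)\cdot(\xi_1,\xi_2)\big)=\alpha_0(s,\tilde\gamma(s))+\big(O(K^{-2}\Delta),O(K^{-2}E\Delta^2)\big).
\]
Divide these two coordinates by $\Delta$ and $E\Delta^2$. After a further bounded affine map, Theorem C applies with $R\approx K^2$ in each planar slice. By \eqref{reg}, each of its intervals meets the spectra of $O(E^2)$ of the functions $h^{J'}$, where $J'\subset J$ and $|J'|=\Delta/K$. For disjoint intervals, $\sum_I\|F_I\|_6^6\lesssim\|F\|_6^6$ by \cite{rdf}. So H\"older's inequality and Fubini's theorem give
\[
\|h^J\|_6^6\lessapprox K^{2+C\epsilon}\sum_{J'}\|h^{J'}\|_6^6 .
\]
After at most $1/\epsilon$ steps we reach intervals with $b\le|J|\le Kb$. For these, $\|h^J\|_\infty\lesssim Kb$ and $\|h^J\|_1\lesssim b^{-2}\int_{J\cap\G}\|u_\eta\|_1$. Hence
\[
\Big\|\sum_Jh^J\Big\|_6^6\lessapprox K^Cb^{-2}\sum_J\|h^J\|_6^6\lesssim K^Cb\int_\G\|u_\eta\|_1\,d\eta .
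\]
The lemma follows, since the spectrum is bounded.
\end{proof}

\subsection*{Tangencies}
Put $\pi_\eta z=(\eta,z(\eta),z'(\eta))$. This triple determines the ray through $z$ along which waves of slope $\eta$ travel. For $p=(\eta,a,b)$ and $p'=(\eta',a',b')$ let
\[
d(p,p')=\max\Big(r^{1/2}|\eta-\eta'|,\ r^{-1/2}|b-b'|,\ \big|a'-a-\tfrac12(b+b')(\eta'-\eta)\big|^{1/2}\Big).
\]
This is a standard invariant metric on the Heisenberg group, and its balls of radius $L$ have volume $8L^4$. By \eqref{reg},
\begin{equation}\label{lip}
d(\pi_\eta z,\pi_{\eta'}z)\lesssim E(1+r^{1/2}|\eta-\eta'|)\qquad(\eta,\eta'\in\G,\ |t_z|\le2r).
\end{equation}
Let $e=(0,1,0)$, so that $\pi_\eta(z+ae)=\pi_\eta z+(0,a,0)$.

\begin{proposition}\label{inc}
There is an absolute constant $c\in(0,1/100)$ with the following property. Let $Y\subset\R^2\times[-2r,2r]$ have at most $E\lambda$ points in each ball of radius $\lambda\in[1,r]$. Let $\W$ be a family of at most $r^{11/10}$ subsets of $\R^3$. Suppose that for $w\in\W$ and $1\le L\le r^{1/2}$,
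\begin{enumerate}[(W1)]
\item $w$ can be covered by $Er^{1/2}/L$ balls of $d$-radius $L$;
\item $|\{(\eta,a)\in\G\times\R:d(\pi_\eta(z+ae),w)\le L\}|\le EL^3r^{-1/2}$ for each $z\in Y$.
\end{enumerate}
Then all but $r^{-c}\#\W$ points $z\in Y$ satisfy
\[
\big|\{\eta\in\G:d(\pi_\eta z,w)\le E\text{ for some }w\in\W\}\big|\le r^{-c}.
\]
\end{proposition}

\begin{proof}
We use the high-low method of Guth, Solomon and Wang \cite{gsw} at a scale chosen by a stopping time. Let $L_j=r^{1/200}K^j$ and $n_j(p)=\#\{w:d(p,w)\le L_j\}$. For $p\in\G\times\R^2$ within distance $E$ of some $w$, let $j(p)$ be the least $j\ge0$ with $n_{j+1}(p)\le K^{5/2}n_j(p)$. Sort these $p$ into $O(\log r)$ classes according to $j=j(p)$ and the dyadic number $N$ with $N\le n_j(p)<2N$. Fix a nonempty class $\X$ and write $L=L_j$. Since $K^{5j/2}\le n_j(p)\le r^{11/10}$,
\begin{equation}\label{LN}
2N\ge(Lr^{-1/200})^{5/2},\qquad r^{1/200}\le L\le r^{9/20}.
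\end{equation}
Let $Y'$ be the set of $z\in Y$ with $|\{\eta:\pi_\eta z\in\X\}|\ge K^{-1/4}$. It suffices to prove
\begin{equation}\label{goal}
\#Y'\lessapprox K^Cr^{-1/200}\#\W,
\end{equation}
for we may then take $\epsilon$ small and $c=\epsilon/5$.

Put $L'=KL/E^2$. For $z\in Y$ consider the points $\pi_\eta(z+ae)$, with $\eta\in\G$ and $|a|\le L'^2$, that lie within $2EL$ of $\X$. Let $\W_z$ consist of the $w$ that come within $3EL$ of one of them. If $\eta$ is confined to an interval of length $L'r^{-1/2}$, then by \eqref{lip} all the corresponding $w$ come within $KL$ of a single point of $\X$. There are at most $2K^{5/2}N$ such $w$. Hence
\begin{equation}\label{Wz}
\#\W_z\lessapprox K^{3/2}Nr^{1/2}/L .
\end{equation}
Fix a positive Schwartz function $\varphi$ on $\R$ with spectrum in $[-1,1]$.

\emph{Step 1: $Y'$ can be covered by $\lessapprox K^C\#\W/N$ balls of radius $L^2$.}
Let $\mathcal R$ be the $L$-neighborhood of $\X$. Each point of a maximal $L$-separated subset of $\X$ is within $L$ of at least $N$ sets $w$. By (W1), each $w$ is within $L$ of $\lessapprox r^{1/2}/L$ of these points. So $|\mathcal R|\lessapprox L^3r^{1/2}\#\W/N$.

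Let $\omega=Lr^{1/2}$, let $u_\eta$ be the convolution of $\one_{\mathcal R}(\eta,\cdot,\cdot)$ with $(L^2\omega)^{-1}\varphi(a/L^2)\varphi(b/\omega)$, and define $h$ by \eqref{h}. Then $h\gtrsim K^{-1/4}$ on $Y'$. Decompose $u_\eta$ smoothly in the frequency $\alpha$ dual to $a$. We take a low part with $|\alpha|\lesssim1/S$, where $S=L'^2/E$, and dyadic parts with $|\alpha|\approx1/\sigma$, where $L^2\lesssim\sigma\le S$.

Up to an error $O(1/r)$, the low part of $h$ at $z\in Y$ is at most $C/S$ times the measure of
\[
\{(\eta,a):\eta\in\G,\ |a|\le L'^2,\ d(\pi_\eta(z+ae),\X)\le2EL\}.
\]
For each such pair, $\pi_\eta(z+ae)$ is within $3EL$ of at least $N$ members of $\W_z$. By (W2) and \eqref{Wz}, the low part is
\[
\lessapprox(SN)^{-1}\#\W_z\,L^3r^{-1/2}+r^{-1}\lessapprox K^{-1/2}.
\]
So at each $z\in Y'$ some dyadic part has size at least $1/K$. Since $\omega^2/\sigma\ge r/K^2$ and $\sigma\omega\gtrsim L^3r^{1/2}$, Lemma \ref{LV} gives the claim.

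\emph{Step 2: counting in each ball.}
If $L^2\ge r^{1/2}$, we use that each ball contains at most $EL^2$ points of $Y$. By \eqref{LN}, $L^2/N\lesssim r^{1/80-1/8}$, and \eqref{goal} follows.

Suppose $L^2\le r^{1/2}$. Fix one of the balls $B$ and a point $z_0\in Y'\cap B$, and let
\[
V=\{(\eta,a):\eta\in\G,\ |a|\le L'^2,\ d(\pi_\eta(z_0+ae),\X)\le E\}.
\]
For $(\eta,a)\in V$, the point $\pi_\eta(z_0+ae)$ is within $2E$ of a member of $\W_{z_0}$. So (W2) and \eqref{Wz} give $|V|\lessapprox K^{3/2}N/L$. If $z\in B$ and $\pi_\eta z\in\X$, then $(\eta,a)\in V$ whenever $|a-(z-z_0)(\eta)|\le1$, because $|(z-z_0)'(\eta)|\lesssim r^{1/2}$. Now take $\omega=100L^2$ and
\[
u_\eta(a,b)=\big(\one_V(\eta,\cdot)*\varphi\big)(a)\,\varphi(b/\omega).
\]
Then $h(z-z_0)\gtrsim K^{-1/4}$ for $z\in Y'\cap B$. We claim that $\#(Y'\cap B)\lessapprox K^C|V|$. This is clear if $|V|\ge L^2/K$. Otherwise the part of $h$ with $|\alpha|\lesssim L^{-2}$ is $O(1/K)$. So at each point $z-z_0$, with $z\in Y'\cap B$, some dyadic part with $1\lesssim\sigma\le L^2$ has size at least $1/K$. By Lemma \ref{LV}, the points belonging to a given $\sigma$ lie in $\lessapprox K^C|V|/\sigma$ balls of radius $\sigma$, and each of these contains $O(E\sigma)$ of them. This proves the claim. Together with Step 1 it gives $\#Y'\lessapprox K^C\#\W/L$, which implies \eqref{goal}.
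\end{proof}

\section{Localization to small cubes}

Fix $f$ and $\mu$ as in Proposition \ref{mainprop}. Call $z$ a \emph{peak} if $t_z\ge1$ and $|Uf(z)|>\mu t_z^{1/2}$. Choose $\delta>0$ small in terms of $c$ and $\delta_0$, put $\nu=\delta/100$, and then choose a large constant $A$. Let $r_0$ be the least power of $2$ exceeding $\mu^{-A}$, and let $r_k$ be the greatest power of $2$ not exceeding $r_{k-1}^{1+\nu}$. Good caps in $\Theta_{r_k}$ are those of Lemma \ref{good} with $E=E_k=r_k^\delta$. Every fixed power of $E_k$ that occurs below is at most $r_k^{\min(\delta_0,c/8)}$.

\begin{proposition}\label{loc}
Let $r_{n-1}\ge r_0^2$, and let $Z$ be a finite $1$-separated set of peaks with $r_{n-1}\le t_z<r_n$. There are sets $X_\theta\subset\R^2$, $\theta\in\Theta_{r_n}$, which are empty unless $\theta$ is good, with the following properties.
\begin{enumerate}[(i)]
\item $|X_\theta\cap T|\le r_n^{-c/4}|T|$ for every parallelogram
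\begin{equation}\label{T}
T=\{y:|y_1-b|\le r_n,\ |y_2+\eta y_1-a|\le1\},\qquad\eta\in\theta^* .
\end{equation}
\item Let $\Pi=\sum_\theta P_\theta\one_{X_\theta}P_\theta$. If $g$ is admissible at all scales in $[r_{n-1},r_n]$ and $|Ug(z)|\ge\frac12\mu t_z^{1/2}$ on $Z$, then
\[
\mu^4\sum_{z\in Z}t_z\lesssim\log^Cr_0\,\jb{\Pi g,g}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: cubes.} Give each $z$ the weight $t_z$. Translate the dyadic grid of $\R^3$ at random, and for $0\le k<n$ call its cubes of side $r_k$ the $k$-cubes. Discard each $z$ that lies within $r_k^{1-\nu}$ of the boundary of its $k$-cube for some $k<n$. Since $\sum6r_k^{-\nu}\le1/2$, for some translate at least half of the weight remains. We keep the name $Z$ for what remains. Let $t_Q$ be the time coordinate of the center of a cube $Q$. We regard $\R^3$ as the only $n$-cube, with $t_Q=0$.

\emph{Step 2: plates.} Let $1\le k\le n$, and write $r=r_k$, $E=E_k$. For $z\in Z$ in a $k$-cube $Q$ and good $\theta\in\Theta_r$, define the plate
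\[
\Lambda(z,\theta)=\{y:|y-x_z-(t_z-t_Q)v_\theta|_\theta\le E\}.
\]
Delete it if it meets $\Lambda(\tilde z,\theta)$ for some $\tilde z\in Z\cap Q$ in a different $(k-1)$-cube. When $k=n$ we delete more. As long as some parallelogram \eqref{T} meets more than $r^{(1-c)/2}$ surviving plates belonging to its cap $\theta$, we select that parallelogram and delete those plates.

For a $(k-1)$-cube $q$, let $X_{q,\theta}$ be the union of the surviving plates $\Lambda(z,\theta)$ with $z\in q$; it is empty if $\theta$ is not good. For $k=n$ put $X_\theta=\bigcup_qX_{q,\theta}$. A plate meets $T$ in area $O(E/|\theta|)=O(E^3r^{1/2})$, so (i) holds.

We claim that there is $Z'\subset Z$, carrying half of the weight, such that for all $z\in Z'$ and $1\le k\le n$,
\begin{equation}\label{few}
\#\{\theta\in\Theta_{r_k}:\theta\text{ is not good, or }\Lambda(z,\theta)\text{ is deleted}\}\le E_k^{-1/5}r_k^{1/2}.
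\end{equation}
Fix $k$ and a $k$-cube $Q$, measure time from $t_Q$, and let $\G$ be the union of the good caps. Let $Q'\subset Q$ be a grid cube of side $r$, and put $Z^*=Z\cap Q\cap CQ'$. By Lemma \ref{KT} and the choice of $A$, the set $Z$ has at most $E\lambda$ points in any ball of radius $1\le\lambda\lesssim r$. (For $k=n$, cover the larger balls by $O(r^{3\nu})$ balls of radius $r_{n-1}/2$.)

Suppose that $z\in Q'$ and that $\Lambda(z,\theta)$ is deleted because of $\tilde z$. Then
\[
|z-\tilde z|\ge r^{1-2\nu},\qquad|x_z-x_{\tilde z}+(t_z-t_{\tilde z})v_\theta|\lesssim E^3r^{1/2}.
\]
So $\tilde z\in Z^*$ and $|t_z-t_{\tilde z}|\ge r/E$. Moreover, for every $\eta\in\theta$ the point $\pi_\eta z$ is within $E^C$ of $w_{\tilde z}=\{\pi_{\eta'}\tilde z:\eta'\in\G\}$. Divide time into intervals of length $r/E^2$. For each of the $O(E^4)$ pairs of nonadjacent intervals, let $Y$ consist of the points of $Z\cap Q'$ in the first, and let $\W$ consist of the $w_{\tilde z}$ with $\tilde z\in Z^*$ in the second.

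Condition (W1) follows from \eqref{lip}. If $d(\pi_\eta(z+ae),w_{\tilde z})\le L$, then \eqref{lip} gives
\[
|(z-\tilde z)'(\eta)|\le E^CLr^{1/2},\qquad|a+(z-\tilde z)(\eta)|\le E^CL^2 .
\]
Since $|t_z-t_{\tilde z}|\ge r/E^2$, the first inequality and \eqref{reg} confine $\eta\in\G$ to an interval of length $E^CLr^{-1/2}$. This proves (W2). By Proposition \ref{inc}, all but $E^Cr^{-c}\#Z^*$ points of $Z\cap Q'$ lose at most $E^Cr^{1/2-c}$ plates in this way.

Now let $k=n$, and consider the selected parallelograms that deleted a plate of some $z\in Q'$. Each of them deleted more than $r^{(1-c)/2}$ plates of points of $Z^*$. So there are $O(r^{c/2}\#Z^*)$ of them. To the parallelogram \eqref{T} associate $w_T=\{(\eta,a,b'):|b'-b|\le r\}$. Conditions (W1) and (W2) for $w_T$ follow directly from the definition of $d$. If $y\in\Lambda(z,\theta)\cap T$, then comparison with the point $(y,0)$ shows that $d(\pi_{\eta'}z,w_T)\le E^C$ for all $\eta'\in\theta$. By Proposition \ref{inc}, all but $O(r^{-c/2}\#Z^*)$ points of $Z\cap Q'$ lose at most $E^Cr^{1/2-c}$ further plates.

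The weights vary by a factor $O(r^\nu)$ on $Z^*$, and the sets $Z^*$ have bounded overlap. So the exceptional points at level $k$ carry a fraction at most $r_k^{-c/4}$ of the weight. Summing over $k$ and using Lemma \ref{good} proves the claim.

\emph{Step 3: operators.} For a $(k-1)$-cube $q$ in a $k$-cube $Q$ put
\[
\Pi_q=\sum_{\theta\in\Theta_{r_k}}U(-t_Q)P_\theta\one_{X_{q,\theta}}P_\theta U(t_Q).
\]
For fixed $\theta$ the sets $X_{q,\theta}$, $q\subset Q$, are disjoint. Hence $\Pi_q\ge0$ and $\sum_{q\subset Q}\Pi_q\le I$, and therefore
\[
\sum_{q\subset Q}\|\Pi_qh\|_2^2\le\sum_{q\subset Q}\jb{\Pi_qh,h}\le\|h\|_2^2 .
\]
For a $0$-cube $B$ with ancestors $B=q_0\subset\dots\subset q_{n-1}$, put $g_B=\Pi_{q_0}\cdots\Pi_{q_{n-1}}g$. Iterating the last inequality gives
\begin{equation}\label{bessel}
\sum_B\|g_B\|_2^2\le\jb{\Pi g,g}.
\end{equation}

Fix $z\in Z'\cap B$. We show that $g_B$ is close to $g$ as seen from $z$. Let $\|h\|_{(k)}$ be the infimum of
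\[
\sum_{\theta\in\Theta_{r_k}}\sup_y\jb{y-x_z}_\theta^{-1/5}|h_\theta(y)|
\]
over all decompositions $U(t_z)h=\sum h_\theta$ in which $h_\theta$ has spectrum in $\{\xi_1/\xi_2\in\theta^*\}$. If $i\le k$, each $\theta^*$ meets $\tau^*$ for at most three $\tau\in\Theta_{r_i}$, and for these $|y|_\theta\lesssim|y|_\tau$. So Lemma \ref{kernel} gives, for $|s|\le r_i$,
\begin{equation}\label{down}
\sum_{\tau\in\Theta_{r_i}}\sup_y\jb{y-x_z-sv_\tau}_\tau^{-1/5}|P_\tau U(t_z-s)h(y)|\lesssim\|h\|_{(k)}.
\end{equation}
Applying Lemma \ref{kernel} once more, we get $\|\Pi_{q_{i-1}}h\|_{(i)}\lesssim\|h\|_{(k)}$ for $1\le i\le k$.

Next, if $Q$ is the $k$-cube containing $q=q_{k-1}$, then
\[
U(t_z)(I-\Pi_q)g=\sum_{\theta\in\Theta_{r_k}}U(t_z-t_Q)P_\theta(1-\one_{X_{q,\theta}})P_\theta U(t_Q)g .
\]
We have $|P_\theta U(t_Q)g|\lesssim r_k^\nu(t_z/r_k)^{1/2}$, by Lemma \ref{avg} if $k<n$ and by admissibility if $k=n$. If $\Lambda(z,\theta)$ survives, then $1-\one_{X_{q,\theta}}(y)\le E_k^{-1/5}\jb{y-x_z-(t_z-t_Q)v_\theta}_\theta^{1/5}$. The other caps are counted in \eqref{few}. Hence $\|(I-\Pi_{q_{k-1}})g\|_{(k)}\lesssim E_k^{-1/6}t_z^{1/2}$. Now write
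\[
g-g_B=\sum_{k=1}^n\Pi_{q_0}\cdots\Pi_{q_{k-2}}(I-\Pi_{q_{k-1}})g .
\]
In the $k$th term only $k-1$ operators act on the error, however large $n$ is. Since $E_k$ grows doubly exponentially,
\begin{equation}\label{close}
\|g-g_B\|_{(1)}\le\sum_{k\ge1}C^kE_k^{-1/6}\,t_z^{1/2}\le r_0^{-\delta/7}t_z^{1/2}.
\end{equation}

\emph{Step 4: the estimate on $B$.} For $\tau\in\Theta_{r_0}$ put
\[
F_\tau=P_\tau U(t_B)g,\qquad G_\tau=P_\tau U(t_B)g_B,\qquad h_\tau=G_\tau\one_{\{|G_\tau|\le2|F_\tau|\}} .
\]
Then $|h_\tau-F_\tau|\le|G_\tau-F_\tau|$ everywhere. Let $H=\sum_\tau U(t-t_B)P_\tau h_\tau$. By \eqref{down}, \eqref{close} and Lemma \ref{kernel}, $|H(z)-Ug(z)|\le\frac14\mu t_z^{1/2}$ on $Z'\cap B$, if $A$ is large. The weights are comparable on $B$ and are at least $r_0^2$. So Proposition \ref{L4}(b) gives
\[
\mu^4\sum_{z\in Z'\cap B}t_z\lesssim\log^Cr_0\sum_\tau\|h_\tau\|_2^2\le\log^Cr_0\,\|g_B\|_2^2 .
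\]
Summing over $B$ and using \eqref{bessel} proves (ii).
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Proposition \ref{mainprop}]
It is enough to bound $\sum_{z\in Z}t_z$ for finite $1$-separated sets $Z$ of peaks. Proposition \ref{L4}(a), applied to each dyadic range of times, handles the peaks with $t_z\le r_0^3$. Divide the others into blocks $r_{n-1}\le t_z<r_n$. After splitting the indices into $O(1)$ classes, we may assume that the blocks $n_1<n_2<\cdots$ satisfy $r_{n_i}^{10}\le r_{n_{i+1}-1}$. Let $\Pi_i$ be the operator given by Proposition \ref{loc} for the $i$th block.

We remove from $f$, in turn, the part used by each block. Let $S$ have a smooth multiplier with values in $[0,1]$, supported in $\Sigma$ and equal to $1$ on the spectrum of $f$. Put $f_1=f$, $g_i=Sf_i$ and $f_{i+1}=f_i-S\Pi_iSf_i$. Since $0\le S\Pi_iS\le I$, we have $\|f_{i+1}\|_2^2\le\|f_i\|_2^2-\jb{\Pi_ig_i,g_i}$. Thus $\sum_i\jb{\Pi_ig_i,g_i}\le\|f\|_2^2$. It remains to check that
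\[
g_i=f-\sum_{j<i}S^2\Pi_jg_j
\]
satisfies the hypotheses of Proposition \ref{loc}(ii).

Let $C_0$ bound the $L^1$ norms of the kernels of all $P_\theta$. Assume inductively that $\|P_\theta g_j\|_\infty\le2C_0$ for $j<i$ and good $\theta\in\Theta_{r_{n_j}}$. Let $\theta'\in\Theta_R$ with $R\ge r_{n_i-1}$, and write $r=r_{n_j}$. Then
\[
\|P_{\theta'}\Pi_jg_j\|_\infty\lesssim\begin{cases}r^{-c/4},&|\theta'|\le1/r,\\1,&1/r<|\theta'|\le r^{-1/3},\\0,&|\theta'|>r^{-1/3}.\end{cases}
\]
Indeed, $P_{\theta'}P_\theta\ne0$ for at most three good $\theta\in\Theta_r$. For these, $|\theta'|\le2|\theta|\le r^{-1/3}$, and the kernel of $P_{\theta'}P_\theta$ is $O(w_{\theta'})$. If $|\theta'|\le1/r$, then $w_{\theta'}$ is essentially constant on the parallelograms \eqref{T} with $\eta\in\theta^*\cap\theta'^*$, and Proposition \ref{loc}(i) applies.

The middle case occurs for at most one $j$. It does not occur at all if $\theta'$ is a good cap of $\Theta_{r_{n_i}}$. For large $A$ this closes the induction, and it shows that $g_i$ is admissible at scale $R$ with a constant independent of $A$. At most $4r$ caps are longer than $1/r$. So for $t\ge r_{n_i-1}$, Lemma \ref{kernel} gives
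\[
\|U(t)(f-g_i)\|_\infty\lesssim\sum_{\theta'\in\Theta_t}\|P_{\theta'}(f-g_i)\|_\infty\lesssim r_0^{-c/4}t^{1/2}+t^{1/10}.
\]
The left side is therefore at most $\frac12\mu t^{1/2}$. Proposition \ref{loc}(ii) now applies to every block, and $\log r_0\approx\log(1/\mu)$.
\end{proof}

\begin{proof}[Proof that Proposition \ref{mainprop} implies Theorem \ref{main}]
By a partition of unity, rotations and dilations, we may assume that $\chi$ is supported in $\Sigma$. Lemma \ref{kernel} handles $|t|\le1$. Complex conjugation reduces $t\le-1$ to $t\ge1$ for $-\Omega$. Give $\R^2\times[1,\infty)$ the measure $t\,dx\,dt$, and put $\mathcal Tf=t^{-1/2}U(t)\chi(D)f$. By Lemma \ref{kernel}, $\mathcal T$ is bounded on $L^\infty$. With Proposition \ref{mainprop}, this shows that $\mathcal T$ is of restricted weak type $(q,q)$ for every $q>4$. By real interpolation it is bounded on $L^q$, and also on $L^{q,1}$, for $4<q<\infty$.
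\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}(i)]
Let $q=p'$ and $m_k=\phi\,m(2^k\cdot)$. Assume that $\|m_k\|_{B_p}\le1$; then $\|\widehat{m_k}\|_1\lesssim1$. Let $\chi=1$ on $\{1/2\le\rho\le2\}$, and put
\begin{equation}\label{sub}
T_k=m_k(2^{-k}\rho(D))=\frac1{2\pi}\int\widehat{m_k}(t)\,U(2^{-k}t)\chi(2^{-k}D)\,dt .
\end{equation}
By H\"older's inequality in $t$ and Theorem \ref{main}, $\|T_kf\|_q\lesssim\|f_k\|_q$. Here $f_k$ is a Littlewood-Paley piece of $f$, so that $\sum\|f_k\|_q^q\lesssim\|f\|_q^q$.

To sum over $k$ we bound the Fefferman-Stein sharp function of a finite sum $\sum T_kf$, as in \cite{prs}. Let $Q\ni x$ be a square of side $2^{-n}$, and let $\mathcal M$ be the Hardy-Littlewood maximal operator. By Poincar\'e's inequality, the terms with $k\le n$ have mean oscillation $\lesssim\sup_k\mathcal M(2^{-k}\nabla T_kf)(x)$ on $Q$. This function has $L^q$ norm $O(\|f\|_q)$.

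For $k=n+i$ with $i\ge1$, write $T_k=T'_{k,i}+T''_{k,i}$ according to whether $|t|\le2^{i/10}$ or $|t|>2^{i/10}$ in \eqref{sub}. The operator $\sum_iT'_{n+i,i}$ is bounded on $L^2$. By the proof of Lemma \ref{kernel}, the rescaled multiplier of $T'_{k,i}$ has $H^{5/4}$ norm $O(2^{3i/20})$. So on $Q$,
\[
|T'_{n+i,i}(f\one_{\R^2\setminus3Q})|\lesssim2^{3i/20-i/4}\big(\mathcal M|f|^2(x)\big)^{1/2}.
\]
Thus the operators $T'$ contribute $O((\mathcal M|f|^2(x))^{1/2})$.

Let $\mathcal A_i$ denote averaging over discs of radius $2^{i+1}$. The sublinear operator $f\mapsto\one_{\{t>2^{i/10}\}}\mathcal A_i|\mathcal Tf|$ is bounded on $L^{q_0}$ for $4<q_0<q$. By Lemma \ref{avg} with $r=1$ and $j=2^{i/20}$, it has norm $O(2^{-i/40})$ on $L^\infty$. So it has norm $O(2^{-\epsilon' i})$ on $L^q$ for some $\epsilon'>0$, and the same holds for negative $t$. Rescale, use H\"older's inequality in $t$, and replace the supremum over $n$ by an $\ell^q$ sum. The contribution of the operators $T''$ then has $L^q$ norm $\lesssim\sum_i2^{-\epsilon' i}(\sum_k\|f_k\|_q^q)^{1/q}\lesssim\|f\|_q$.
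\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}(ii)]
Testing on $\mathcal F^{-1}[\phi\circ\rho]$ bounds the middle quantity by the first. By (i), it remains to prove that $\|m\|_{B_p}\lesssim\|\mathcal K\|_p$ when $m$ is supported in $[1/2,2]$ and $\mathcal K=\mathcal F^{-1}[m\circ\rho]$.

After a rotation, $\kappa$ has a nonzero absolutely continuous part on $[-1,1]$. So there is a subset of $[-1,1]$ of positive measure such that $\kappa(I)\approx|I|$ for all intervals $I$ centered in it with $|I|\le1$. For dyadic $R\ge1$ choose $\approx R^{1/2}$ disjoint such intervals of length $\ell=R^{-1/2}$. Let $a_R=\sum\chi_I$ be a sum of nonnegative bumps adapted to them, with $\int a_R\approx1$. Let $\psi_0\in C_c^\infty((0,\infty))$ equal $1$ on a sufficiently large interval. For $z=(x,t)$ with $R\le1+|t|<2R$, put
\[
k_t(x)=\int a_R(\eta)\,\widehat{\psi_0}(z(\eta))\,d\eta .
\]
The substitution $\xi=s(\eta,1)$ shows that $\int\mathcal Kk_t\,dx=\widehat m(t)\int a_R/\gamma$. By interpolation, it suffices to prove
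\begin{equation}\label{schur}
\int|k_t(x)|\,dx\lesssim(1+|t|)^{1/2},\qquad\int|k_t(x)|(1+|t|)^{1/2}\,dt\lesssim1 .
\end{equation}
On each $I$ the function $z'$ varies by $O(1/\ell)$. If $|z'|\gg1/\ell$ there, integrate by parts in $\eta$, and do so a second time in the term containing $\chi_I'$. Since $\widehat{\psi_0}$ has Schwartz antiderivatives of all orders, this gives
\[
|k_t(x)|\lesssim\sum_I\int_I(1+\ell|z'(\eta)|)^{-2}(1+|z(\eta)|)^{-4}\,(d\eta+d\kappa).
\]
The first bound in \eqref{schur} follows. For the second, note that $|z(\eta)|+|z'(\eta)|\approx|x+tv(\eta)|$. So each $R$ that is not comparable to $1+|x|$ contributes $O(R^{3/2}\max(R,|x|)^{-2})$, which is summable. For the remaining $O(1)$ values of $R$, the identity $\det(x,v)=\gamma z'-\gamma'z$ bounds the integrand by $C(1+\ell|\det(x,v(\eta))|)^{-2}(1+|z(\eta)|)^{-2}$. The direction of $v$ turns monotonically, by an angle $\approx\ell$ on each $I$. So these $R$ contribute $\lesssim R^{1/2}\ell\sum_{j\ge1}j^{-2}\lesssim1$.
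\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}(iii)]
Now $\kappa$ is singular in every rotated coordinate system. So $[-3,3]$ has finite partitions for which $\sum(|I|\kappa(I))^{1/2}$ is arbitrarily small, and Lemma \ref{count} gives $\#\Theta_R=o(R^{1/2})$. By Lemma \ref{kernel} and interpolation with $L^2$, $\|\phi(\rho)e^{iR\rho}\|_{M^p}=o(R^{1/p-1/2})$. If $R_k$ increases fast enough, then $m(s)=\phi(s)\sum_kR_k^{1/2-1/p}e^{iR_ks}$ satisfies $m\circ\rho\in M^p$ and $\|m\|_{B_p}=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first inequality combines Theorem \ref{mult}(i) for $\Omega$ with Theorem \ref{mult}(ii) for the disc. The second follows from (i) and H\"older's inequality on dyadic intervals.

Split $(1-s)_+^{2/p-3/2}$ into a smooth part and a part $m$ supported near $s=1$. Composed with $\rho$, the smooth part lies in $H^{5/4}$, so its kernel is integrable. We have $|\widehat m(t)|\lesssim(1+|t|)^{1/2-2/p}$. By \eqref{sub}, the contributions of $t\ge1$ and $t\le-1$ to $m(\rho(D))f$ are finite sums of terms $\mathcal T^*F$, for $\Omega$ or for $-\Omega$ and up to rotation, dilation and conjugation. Here $|F(x,t)|\lesssim t^{-2/p}|f(x)|$, so $F$ has norm $O(\|f\|_p)$ in $L^{p,\infty}(t\,dx\,dt)$. Finally, $\mathcal T^*$ is bounded on $L^{p,\infty}$, because $\mathcal T$ is bounded on $L^{p',1}$.
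\end{proof}

\end{document}
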